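\documentclass[10pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\cyl}{\operatorname{cyl}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\inn}{\operatorname{int}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\eub}[1]{\underline{E}#1}
\newcommand{\wt}[1]{\widetilde{#1}}

\begin{document}

\title{On groups which act properly and cocompactly on Euclidean space
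but on no contractible cell complex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We construct discrete groups which act properly and cocompactly by
  homeomorphisms on Euclidean space, or on a $3$-dimensional absolute
  retract, but have no proper cocompact cellular action on a contractible
  $CW$-complex. In every even dimension $n \ge 8$ we obtain such a group
  acting on a contractible $n$-manifold, by lifting a homeomorphism of
  order $23$ of a closed aspherical manifold with finitely many fixed
  points. This gives a negative answer to the Manifold Model Question of
  Davis and L\"uck for groups whose non-trivial finite subgroups have odd
  order and finite normalizers.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

An action of a discrete group on a $CW$-complex is \emph{cellular} if it
permutes the open cells. A group is \emph{of type $F_*$} if it has a proper
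cocompact cellular action on a contractible $CW$-complex. Nothing is
required of the fixed point sets, so this is weaker than having a cocompact
model for the classifying space for proper actions. All absolute
neighborhood retracts (ANRs) below are locally compact, separable and
metrizable. An absolute retract is a contractible ANR. The proof of the
following result is completed in Section~\ref{sec:manifolds}.

\begin{theorem} \label{the:main}\
  \begin{enumerate}
  \item \label{the:main:AR} For every prime $p \ge 23$ there is a group
    $N \rtimes \IZ/p$, with $N$ torsionfree, which acts properly and
    cocompactly on a $3$-dimensional absolute retract and is not of type
    $F_*$;

  \item \label{the:main:manifold} For every even $n \ge 8$ there is a
    closed aspherical PL manifold $M$ of dimension $n$ with a topological
    action of $\IZ/23$ such that the fixed point set is finite and the
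    group $\Gamma$ of all lifts of the action to the universal covering
    $\wt{M}$ is not of type $F_*$;

  \item \label{the:main:Euclidean} For every even $n \ge 10$ there is a
    virtually torsionfree group which acts properly and cocompactly by
    homeomorphisms on $\IR^n$ and is not of type $F_*$.
  \end{enumerate}
\end{theorem}

These actions are isometric for suitable proper metrics (see~\cite{AMN}),
and so they are geometric actions in the usual sense.

The theorem answers in the negative the question whether a group which acts
geometrically on an absolute retract has to be of type $F_*$. Such actions
are the setting of Bestvina's theory of boundaries~\cite{Bestvina}, as
extended to groups with torsion by Dranishnikov~\cite{Dranishnikov} and
Guilbault--Moran~\cite{Guilbault-Moran}. The answer is positive for
torsionfree groups, by West's theorem that a compact ANR is homotopy
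equivalent to a finite complex~\cite{West}. It is positive for proper
$\operatorname{CAT}(0)$-spaces by a theorem of Ontaneda~\cite{Ontaneda}.
(Compare the discussion preceding~\cite[Corollary~1.2]{Guilbault-Moran}.)
To our knowledge the general case has been open, also for actions on
manifolds.

Consider an extension $1 \to \pi \to \Gamma \to G \to 1$, where $G$ is
finite and $\pi$ is the fundamental group of a closed aspherical
$n$-manifold. The \emph{Manifold Model Question}
of~\cite[Introduction]{Davis-Lueck} asks for a $\Gamma$-$CW$-model for the
classifying space for proper actions $\eub{\Gamma}$ whose underlying space
is an $n$-manifold. There are counterexamples due to
Davis--Leary~\cite{Davis-Leary} and
Block--Weinberger~\cite{Block-Weinberger}. Davis and L\"uck list three
cases in which none was known. The first is that every non-trivial finite
subgroup has finite normalizer. For this case we deduce in
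Section~\ref{sec:manifolds}

\begin{corollary} \label{cor:models} Let $\Gamma$ be as in
  Theorem~\ref{the:main}~(\ref{the:main:manifold}), constructed in
  Section~\ref{sec:manifolds}. Then:
  \begin{enumerate}
  \item \label{cor:models:normalizer} Every non-trivial finite subgroup of
    $\Gamma$ has order $23$ and is its own normalizer;
  \item \label{cor:models:MMQ} The Manifold Model Question has a negative
    answer for $\Gamma$;
  \item \label{cor:models:linear} No proper cocompact action of $\Gamma$ on
    a contractible manifold without boundary is locally linear.
  \end{enumerate}
\end{corollary}

The equivariant cell structure in the definition of a manifold model is
essential for~(\ref{cor:models:MMQ}), since the extension is realized by
homeomorphisms of $M$. In particular we do not obtain a counterexample to
topological Nielsen realization. Nor do we decide whether a group with a
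locally linear proper cocompact action on a contractible manifold is of
type $F_*$.

The closest earlier examples are those of
Leary--Nucinkis~\cite{Leary-Nucinkis} and Davis--Leary~\cite{Davis-Leary}.
There a cocompact model for $\eub{\Gamma}$ is ruled out by the centralizers
or the conjugacy classes of finite subgroups, and this does not rule out
type $F_*$. Our obstruction is the ideal class which Swan~\cite{Swan}
applied to a problem of Steenrod. It is well known that actions of finite
groups on compact manifolds can have non-trivial finiteness obstructions if
asphericity is not required; see~\cite{Quinn} and, for related
results,~\cite{Anderson-Pedersen, Kwasik-Schultz}. The task is to realize
Swan's class on an aspherical space. We do so with a kernel in the style of
Bestvina--Brady~\cite{Bestvina-Brady}, taken inside a graph-wreath product
in the sense of~\cite{Kropholler-Martino}. Closed manifolds are then
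obtained from the reflection group trick of Davis, which was used
equivariantly in~\cite{Davis-Leary}.


\section{The ideal class of an action}
\label{sec:class}

We begin with the definition and the formal properties of Swan's invariant.
Throughout, $p$ is an odd prime, $C$ is cyclic of order $p$, and $T$ is
infinite cyclic with generator $t$. Homology is singular homology with
integer coefficients.

Let $\zeta$ be a primitive $p$-th root of unity and put
$R = \IZ[\zeta,1/p]$. Since $\IZ[1/p]C \cong \IZ[1/p] \times R$, the
Dedekind ring $R$ is flat over $\IZ C$. The prime ideal of $\IZ[\zeta]$
over $p$ is principal, so $\wt{K}_0(R)$ is the ideal class group $\Cl$ of
$\IZ[\zeta]$. We write it additively. For a finitely generated
$\IZ C$-module $B$, the $R$-module $R \otimes_{\IZ C} B$ has a finite
projective resolution and hence defines an element
$$[B] \in \wt{K}_0(R) = \Cl.$$
This class is additive in exact sequences. It vanishes if $C$ acts
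trivially on $B$. It also vanishes if $B = \IZ C \otimes_{\IZ} B'$ for a
finitely generated abelian group $B'$, because then $R \otimes_{\IZ C} B$
has a finite free resolution. By~\cite{Rim} every element of $\Cl$ is the
class of a finitely generated projective $\IZ C$-module. We have
$\Cl \not= 0$ for all $p \ge 23$. For $p = 23$ the group $\Cl$ has order
three and $\IQ(\zeta + \zeta^{-1})$ has class number one
(see~\cite[Theorem~11.1 and the tables]{Washington}).

\begin{definition} \label{def:sigma} Let $(X,A)$ be a pair of $C$-spaces
  such that $\bigoplus_k H_k(X,A)$ is finitely generated. Its \emph{ideal
    class} is
  $$\sigma(X,A) := \sum_{k \ge 0} (-1)^k \cdot [H_k(X,A)] \in \Cl.$$
  We write $\sigma(X)$ for $\sigma(X,\emptyset)$.
\end{definition}

\begin{lemma} \label{lem:sigma}\
  \begin{enumerate}
  \item \label{lem:sigma:additive} If two of $\sigma(X)$, $\sigma(A)$ and
    $\sigma(X,A)$ are defined, then so is the third, and
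    $\sigma(X) = \sigma(A) + \sigma(X,A)$;

  \item \label{lem:sigma:finite} If $(X,A)$ is a relative $CW$-complex with
    finitely many cells and a cellular $C$-action, then $\sigma(X,A) = 0$;

  \item \label{lem:sigma:germ} Let $X$ and $X'$ be closed invariant
    subpolyhedra of a polyhedron with a free PL action of $C$. If they
    agree outside a compact set and $\sigma(X)$ is defined, then
    $\sigma(X')$ is defined and equal to $\sigma(X)$;

  \item \label{lem:sigma:dual} If $p = 23$ and $\sigma(X,A)$ is defined,
    then $\sigma(X,A) = \sum_k (-1)^k \cdot [H^k(X,A)]$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (\ref{lem:sigma:additive}) Use the long exact sequence of the pair.
  \\[1mm]
  (\ref{lem:sigma:finite}) As $p$ is odd, $C$ preserves the orientation of
  every cell which it leaves invariant. So each cellular chain module is a
  finite sum of copies of $\IZ$ and $\IZ C$, and has class zero.
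  \\[1mm]
  (\ref{lem:sigma:germ}) Choose an invariant triangulation in which $X$ and
  $X'$ are subcomplexes. Apply the first two assertions to
  $(X, X \cap X')$ and $(X', X \cap X')$.
  \\[1mm]
  (\ref{lem:sigma:dual}) By the Universal Coefficient Theorem it is enough
  to prove
  $$[\hom_{\IZ}(B,\IZ)] - [\Ext^1_{\IZ}(B,\IZ)] = [B]$$
  for every finitely generated $\IZ C$-module $B$, where $C$ acts
  contragrediently on the left. Both sides are additive in short exact
  sequences, so we may assume that $B$ is free over $\IZ$. Put
  $B_R = R \otimes_{\IZ C} B$. Since $R$ is unramified over $\IZ[1/p]$, the
  trace identifies $\hom_R(B_R,R)$ with
  $$\hom_{\IZ[1/p]}(B_R,\IZ[1/p]) \cong R \otimes_{\IZ C} \hom_{\IZ}(B,\IZ).$$
  This identification is semilinear for complex conjugation. Hence the
  class of $\hom_{\IZ}(B,\IZ)$ is $-\overline{[B]}$. The product of an ideal
  with its conjugate is extended from $\IQ(\zeta + \zeta^{-1})$ and
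  therefore principal. Thus $-\overline{[B]} = [B]$.
\end{proof}

\begin{lemma} \label{lem:obstruction} Let $K$ be a finite-dimensional
  compact aspherical ANR with a $C$-action satisfying $\sigma(K) \not= 0$.
  Let $\Gamma$ be the group of all lifts of the action to $\wt{K}$. Then
  $\Gamma$ acts properly and cocompactly on the absolute retract $\wt{K}$
  and is not of type $F_*$.
\end{lemma}
\begin{proof}
  We have an extension $1 \to \pi \to \Gamma \to C \to 1$ with
  $\pi = \pi_1(K)$. The space $\wt{K}$ is a weakly contractible ANR, hence
  contractible. The action of $\pi$ on it is proper and cocompact, and so is
  that of $\Gamma$. The group $\pi$ is torsionfree, since $K$ is dominated
  by a finite complex.

  Suppose that $\Gamma$ has a proper cocompact cellular action on a
  contractible $CW$-complex $X$. There are finitely many orbits of cells,
  and their stabilizers are finite. Thus $\pi$ permutes the cells freely,
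  and $\pi \backslash X$ is a finite complex with a cellular $C$-action. Both
  $H_k(\pi \backslash X)$ and $H_k(K)$ are isomorphic as $\IZ C$-modules to
  $H_k(\pi)$ with the action induced by conjugation. Now
  Lemma~\ref{lem:sigma}~(\ref{lem:sigma:finite}) gives the contradiction
  $\sigma(K) = \sigma(\pi \backslash X) = 0$.
\end{proof}


\section{Cocompact complexes with projective homology}
\label{sec:complex}

Fix a finitely generated projective $\IZ C$-module $Q$. In this section we
build a group $G$ containing $C$, and a cocompact $G$-complex whose failure
to be contractible is measured by $Q$. The input is a variant of the mapping
telescope of an idempotent, the standard device for realizing finiteness
obstructions (see~\cite{Wall, Ferry}). Let $C$ act on $D^2$ by rotations,
freely on $S^1$.

\begin{lemma} \label{lem:L} There are a flag complex $L$ of dimension at
  most three with a free cocompact simplicial action of $C \times T$, and a
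  $C$-map $i \colon S^1 \to L$, with the following property. The $C$-space
  $L^+ := L \cup_i D^2$ is simply connected, $H_2(L^+) \cong Q$, and
  $\wt{H}_k(L^+) = 0$ for $k \not= 2$.
\end{lemma}
\begin{proof}
  Choose an idempotent endomorphism $e$ of $F = \IZ C^r$ with image $Q$.
  Let $C \times T$ act on $S^1 \times \IR$ by rotation and translation.
  Attach $r$ free orbits of $2$-cells by constant maps. The second homology
  of the result is $F[t,t^{-1}]$, and all its elements are spherical. So we
  can attach $r$ free orbits of $3$-cells in such a way that the boundary
  map is
  $$1 - te \colon F[t,t^{-1}] \to F[t,t^{-1}].$$
  This map is the identity on $\ker(e)[t,t^{-1}]$ and multiplication by
  $1-t$ on $Q[t,t^{-1}]$. It is therefore injective with cokernel $Q$. Let
  $L$ be the complex obtained and $i$ the inclusion of $S^1 \times \{0\}$.
  Then $i$ induces an isomorphism on fundamental groups, and $L^+$ has the
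  stated properties.

  The quotient $(C \times T) \backslash L$ is a finite $CW$-complex of
  dimension at most three. Choose a homotopy equivalent finite simplicial
  complex of dimension at most three. Replace $L$ by the barycentric
  subdivision of the corresponding covering, which is a flag complex, and
  transport $i$ along the equivariant homotopy equivalence.
\end{proof}

\begin{theorem} \label{the:Y} There are a group $G = N \rtimes C$ with $N$
  torsionfree and a simply connected $G$-$CW$-complex $Y$ such that:
  \begin{enumerate}
  \item \label{the:Y:cells} $Y$ is obtained from $G/C$ by attaching finitely
    many free $G$-cells of dimension at most three;
  \item \label{the:Y:homology} $H_2(Y) \cong \IZ G \otimes_{\IZ C} Q$, and
    $\wt{H}_k(Y) = 0$ for $k \not= 2$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Let $L$ be as in Lemma~\ref{lem:L}. Its right-angled Artin group $A$ is
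  generated by the vertices of $L$, with the relations that adjacent
  vertices commute. Put
  $$\Lambda := A \rtimes (C \times T).$$
  Let $\phi \colon \Lambda \to \IZ$ be the homomorphism which sends every
  vertex of $L$ to $1$, sends $t$ to $1$, and is trivial on $C$. Define
  $G := \ker(\phi)$. Then $G = N \rtimes C$ for $N = G \cap (A \rtimes T)$,
  and $N$ is torsionfree because $A$ is.

  For a simplex $s$ of $L$, possibly empty, let $|s|$ be the number of its
  vertices and $A_s \cong \IZ^{|s|}$ the subgroup which they generate. Let
  $D$ be the geometric realization of the set of all cosets $aA_s$, ordered
  by inclusion. This is the modified Deligne complex of $A$. For a finite
  flag complex it is contractible by~\cite[Theorem~4.3.5]{Charney-Davis}.
  Our $D$ is the directed union of the complexes belonging to the finite
  full subcomplexes of $L$, so it is contractible as well. The formula
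  $(a,h) \cdot bA_s = a\,h(b)A_{hs}$ makes $D$ a $\Lambda$-$CW$-complex. Let
  $D_0 \subseteq D$ be the subcomplex spanned by the cosets $aA_s$ with
  $s \not= \emptyset$.

  The vertices outside $D_0$ are pairwise non-adjacent and form the
  $\Lambda$-orbit of $A_{\emptyset} = \{1\}$. The stabilizer of this vertex
  is $C \times T$. Its link is the barycentric subdivision of $L$ and lies
  in $D_0$. From $\phi(t) = 1$ we get $\Lambda = G \cdot T$ and
  $G \cap (C \times T) = C$. Hence we have, as $G$-spaces,
  \begin{equation} \label{eq:D}
    D = D_0 \cup_{G \times_C L} \bigl(G \times_C \cone(L)\bigr).
  \end{equation}

  Every $k$-simplex of $D_0$ is an $A$-translate of a chain
  $A_{s_0} \subset \cdots \subset A_{s_k}$ with $s_0 \not= \emptyset$. As
  $C \times T$ acts cocompactly on $L$, there are finitely many
  $\Lambda$-orbits of simplices in $D_0$. As it acts freely, the stabilizer
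  in $\Lambda$ of this chain is $A_{s_0}$. The restriction of $\phi$ to
  $A_{s_0}$ is surjective. Consequently the $\Lambda$-orbit of the chain is
  a single $G$-orbit. Its stabilizer in $G$ is free abelian of rank
  $|s_0| - 1$, which is at most $3-k$ since $|s_k| \le 4$.

  For a subgroup $H \cong \IZ^m$ of $G$, the $G$-space $EG \times G/H$ is
  $G$-homotopy equivalent to $G \times_H \IR^m$. Induction over the
  equivariant cells of $D_0$ now shows that $EG \times D_0$ is $G$-homotopy
  equivalent to a free $G$-$CW$-complex $Y_0$ with finitely many orbits of
  cells and $\dim(Y_0) \le 3$ (compare~\cite[Section~6.1]{Geoghegan}).

  Since $C$ acts freely on $L$, there is a $C$-map $L \to EG$. Together with
  the inclusion $L \to D_0$ it gives a $C$-map $f \colon L \to Y_0$. The
  projection $EG \times D_0 \to D_0$ is a non-equivariant homotopy
  equivalence. So~\eqref{eq:D} and the gluing lemma show that
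  $$D' := Y_0 \cup_f \bigl(G \times_C \cone(L)\bigr)$$
  is contractible. We may take $f$ and $i$ to be cellular maps. Define
  $$Y := Y_0 \cup_{f \circ i} \bigl(G \times_C D^2\bigr).$$
  The centers of the discs form an orbit $G/C$, and
  assertion~(\ref{the:Y:cells}) holds.

  The map $f$ extends by the identity of $D^2$ to a $C$-map
  $f^+ \colon L^+ \to Y$. Put
  $$D'' := Y \cup_{f^+} \bigl(G \times_C \cone(L^+)\bigr).$$
  This space arises from $D'$ by attaching copies of the ball $\cone(D^2)$
  along the discs $\cone(S^1)$ in their boundaries. It thus deformation
  retracts onto $D'$ and is contractible. Attaching cones over the simply
  connected space $L^+$ changes neither the set of components nor their
  fundamental groups. Hence $Y$ is simply connected. Finally we have
  isomorphisms of $\IZ G$-modules
  \[
    \wt{H}_k(Y) \cong H_{k+1}(D'',Y) \cong \IZ G \otimes_{\IZ C} \wt{H}_k(L^+).
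    \qedhere
  \]
\end{proof}


\section{The passage from complexes to absolute retracts}
\label{sec:AR}

We will make the homology of $Y$ free by inserting a compact space at each
point of the orbit $G/C$.

\begin{definition} \label{def:Moore} Let $P$ be a finitely generated
  projective $\IZ C$-module. A \emph{compact Moore model} for $P$ is a
  simply connected compact ANR $U$ with a $C$-action which has a fixed
  point, such that $H_2(U) \cong P$ and $\wt{H}_k(U) = 0$ for $k \not= 2$.
\end{definition}

\begin{lemma} \label{lem:Moore} Every finitely generated projective
  $\IZ C$-module $P$ has a compact Moore model of dimension at most three.
\end{lemma}
\begin{proof}
  Write $F = \IZ C^r = P \oplus Q$. Let $S$ be a wedge of $2$-spheres,
  permuted freely by $C$, with $H_2(S) = F$. Choose a cellular $C$-map
  $\epsilon \colon S \to S$ which induces the projection onto $Q$. Let $Z$
  be the union of the mapping cylinders of the inverse sequence
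  $$S \xleftarrow{\;\epsilon\;} S \xleftarrow{\;\epsilon\;} S
  \xleftarrow{\;\epsilon\;} \cdots.$$
  This is a locally finite complex with a $C$-action. Its one-point
  compactification $U = Z \cup \{\infty\}$ is a compact metrizable $C$-space
  of dimension at most three, and $\infty$ is a fixed point.

  We now ignore the action. Maps between wedges of $2$-spheres are
  classified up to homotopy by their effect on $H_2$. So there are a finite
  wedge $S'$ of $2$-spheres and maps $j \colon S' \to S$ and
  $d \colon S \to S'$ with $j \circ d \simeq \epsilon$ and
  $d \circ j \simeq \id$. Up to homotopy equivalence relative to its two
  ends, a mapping cylinder depends only on the homotopy class of the map,
  and the cylinder of a composite is the union of the two cylinders. Apply
  this piece by piece to replace the sequence above first by
  $$S \xleftarrow{\;j\;} S' \xleftarrow{\;d\;} S \xleftarrow{\;j\;} S'
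  \xleftarrow{\;d\;} \cdots \quad \text{and then by} \quad
  S \xleftarrow{\;j\;} S' \xleftarrow{\;\id\;} S' \xleftarrow{\;\id\;} \cdots.$$
  We get a proper homotopy equivalence from $Z$ to
  $\cyl(j) \cup S' \times [0,\infty)$ which is the identity on the first
  copy of $S$. It extends to a pointed homotopy equivalence $u$ from
  $(U,\infty)$ to the mapping cone of $j$, based at the cone point.

  Let $v$ be a pointed homotopy inverse of $u$, and let $O$ be a
  neighborhood of $\infty$. A sufficiently small neighborhood $O'$ of
  $\infty$ stays inside $O$ during a pointed homotopy
  $\id \simeq v \circ u$, and $u$ maps it into a contractible neighborhood
  of the cone point which lies in $v^{-1}(O)$. Hence $O' \to O$ is
  nullhomotopic. So $U$ is locally contractible. Being finite-dimensional,
  it is an ANR (see~\cite[Section~V.10]{Borsuk}).

  The mapping cone of $j$ is simply connected and its reduced homology is
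  concentrated in degree two. The inclusion $S \to U$ of the first copy is a
  $C$-map and induces on $H_2$ an epimorphism with kernel $Q$. Therefore
  $H_2(U) \cong P$ as $\IZ C$-modules.
\end{proof}

\begin{lemma} \label{lem:aspherical} Let $U$ be a compact Moore model for
  $P$. By attaching to $U$, one after the other, finitely many free
  $C$-cells of dimension at most three, one can obtain a compact aspherical
  ANR $K$. It satisfies $\sigma(K) = [P]$.
\end{lemma}
\begin{proof}
  Choose $Q$ with $P \oplus Q \cong \IZ C^r$, and let $G = N \rtimes C$ and
  $Y$ be given by Theorem~\ref{the:Y}. Then $N \backslash Y$ is a finite
  $C$-$CW$-complex with fundamental group $N$. It consists of one fixed
  vertex and free cells of dimension at most three. Form the wedge
  $K' = (N \backslash Y) \vee U$ at this vertex and a fixed point of $U$.
  Its universal covering is the $G$-space
  $$\wt{K'} = Y \cup_{G/C} (G \times_C U).$$
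  The inclusion of a point into an ANR is a cofibration. Hence the reduced
  homology of $\wt{K'}$ is concentrated in degree two, and
  $$H_2(\wt{K'}) \cong \IZ G \otimes_{\IZ C} (Q \oplus P) \cong \IZ G^r.$$
  By the Hurewicz Theorem a $\IZ G$-basis is represented by maps
  $S^2 \to \wt{K'}$. Attach $r$ free $G$-cells of dimension three along
  these maps. The result $X$ is simply connected and acyclic, so
  $K := N \backslash X$ is aspherical. It is obtained from $U$ in the way
  claimed. Attaching a cell to a compact ANR gives a compact ANR
  (see~\cite[Section~V.9]{Borsuk}). By Lemma~\ref{lem:sigma} we have
  $\sigma(K) = \sigma(U) = [P]$.
\end{proof}


\section{Moore models in Euclidean space}
\label{sec:Euclidean}

In this section $p = 23$ and $n \ge 8$ is even. We find a compact Moore
model which is a manifold. The method, a passage from torsions over
$C \times T$ to end obstructions over $C$, is classical
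(see~\cite{Siebenmann-fibering}). We compute the resulting class directly.

We will use the following result from~\cite[Chapters~III--V]{Siebenmann}; for
the PL category see also~\cite{Guilbault}. Let $\varepsilon$ be a tame end of
an open PL manifold of dimension $n \ge 6$. Then $\varepsilon$ has a closed
neighborhood $Z$ which is a connected one-ended PL submanifold with compact
connected boundary, such that
\begin{itemize}
\item the maps $\pi_1(\varepsilon) \to \pi_1(Z)$ and
  $\pi_1(\partial Z) \to \pi_1(Z)$ are bijective;
\item $H_k(\wt{Z},\partial \wt{Z})$ vanishes for $k \not= n-2$, and is a
  finitely generated projective $\IZ\pi_1(Z)$-module for $k = n-2$.
\end{itemize}
Here \emph{tame} means that the fundamental group is stable at
$\varepsilon$ and that $\varepsilon$ has arbitrarily small finitely dominated
neighborhoods. This property is invariant under proper homotopy
equivalences.

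\begin{theorem} \label{the:U} There are a topological $C$-action on $\IR^n$
  which fixes $0$ and is free and PL on $\IR^n - \{0\}$, and an invariant
  compact $n$-dimensional PL submanifold $U \subseteq \IR^n$ with
  $0 \in \inn(U)$, such that:
  \begin{enumerate}
  \item \label{the:U:Moore} $U$ is a compact Moore model for a projective
    module $P$ with $[P] \not= 0$;
  \item \label{the:U:connected} The pair $(U,\partial U)$ and the space
    $\IR^n - \inn(U)$ are $2$-connected.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Choose an idempotent endomorphism $e$ of $F = \IZ C^r$ such that
  $x := [eF]$ is non-zero. Then
  $$a := (1-e) + te$$
  is an automorphism of the free $\IZ[C \times T]$-module $F[t,t^{-1}]$.
  Since $n$ is even, $C$ acts freely and linearly on $S^{n-1}$. Put
  $M_0 = (C \backslash S^{n-1}) \times S^1$ and $I = [0,1]$. There is a PL
  $h$-cobordism $(W;M_0,M_1)$ obtained from $M_0 \times I$ by attaching $r$
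  handles of index two and $r$ handles of index three, such that the
  boundary map in the handle chain complex of $(\wt{W},\wt{M}_0)$ is $a$
  (see the proof of~\cite[Theorem~11.1]{Milnor},
  and~\cite[Chapter~6]{Rourke-Sanderson}).

  The covering of $W$ with fundamental group $T$ is an $h$-cobordism on
  $S^{n-1} \times S^1$. It is a product, by the $s$-Cobordism Theorem and
  $\Wh(T) = 0$. Thus there is a PL homeomorphism
  \begin{equation} \label{eq:product}
    (\wt{W};\wt{M}_0,\wt{M}_1) \cong S^{n-1} \times \IR \times (I;0,1),
  \end{equation}
  which is $T$-equivariant but need not be $C$-equivariant.

  Extend the projection $M_0 \to S^1$ to a PL map $W \to S^1$ and lift it to
  a proper $C$-invariant map $g \colon \wt{W} \to \IR$. After a translation
  we may assume that $0$ is a regular value. Put
  $$W_+ = g^{-1}([0,\infty)), \qquad B = g^{-1}(0), \qquad
  Z_i = W_+ \cap \wt{M}_i \quad (i = 0,1).$$
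  Then $W_+$ is a PL manifold with boundary $Z_0 \cup B \cup Z_1$, the
  manifold $B$ is compact, and $Z_0 = S^{n-1} \times [0,\infty)$.

  We first compute $\sigma(W_+)$. Say that a handle of $\wt{W}$ has
  \emph{level} $j$ if the corresponding generator of the chain complex lies
  in $t^jF$. Choose $m \ge 0$ so large that the $3$-handles of level $\ge 0$
  meet no $2$-handle of level $< -m$. Let $W'$ be the union of the
  $3$-handles of level $\ge 0$, the $2$-handles of level $\ge -m$, and a
  part $J = S^{n-1} \times [-l,\infty) \times I$ of the collar
  $\wt{M}_0 \times I$. Here $l$ is so large that these handles meet the
  collar only in $J$. The homology of $(W',J)$ is that of the complex
  $$F[t] \xrightarrow{\;a\;} t^{-m}F[t]$$
  in degrees three and two. This map is injective with cokernel
  $F^m \oplus eF$. Since $\sigma(J) = 0$, we get $\sigma(W') = x$. The
  polyhedra $W'$ and $W_+$ agree outside a compact set, so
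  Lemma~\ref{lem:sigma}~(\ref{lem:sigma:germ}) implies $\sigma(W_+) = x$.
  Moreover $\sigma(Z_0 \cup B) = \sigma(B) = 0$, and hence
  \begin{equation} \label{eq:W_+}
    \sigma(W_+, Z_0 \cup B) = \sigma(W_+) = x.
  \end{equation}

  The group $C$ has odd order and so preserves the orientation of $\wt{W}$.
  We have $C$-equivariant isomorphisms
  $$H_k(W_+,Z_1) \cong H^{n+1-k}_c(W_+,Z_0 \cup B)
  \cong H^{n+1-k}(W_+,Z_0 \cup B).$$
  The first is Poincar\'e duality. For the second, let $O_s$ be the subset
  which corresponds to $S^{n-1} \times [s,\infty) \times I$
  under~\eqref{eq:product}. The cohomology with compact supports is the
  colimit of $H^*(W_+, Z_0 \cup B \cup O_s)$ for $s \to \infty$, and for
  large $s$ the space $Z_0 \cup B \cup O_s$ deformation retracts onto
  $Z_0 \cup B$. As $n+1$ is odd,
  Lemma~\ref{lem:sigma}~(\ref{lem:sigma:dual}) and~\eqref{eq:W_+} give
  $\sigma(W_+,Z_1) = -x$. Therefore
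  \begin{equation} \label{eq:Z_1}
    \sigma(Z_1) = \sigma(W_+) - \sigma(W_+,Z_1) = 2x.
  \end{equation}

  Using~\eqref{eq:product}, identify $\wt{M}_1$ with $\IR^n - \{0\}$ by a PL
  homeomorphism under which the end contained in $Z_1$ corresponds to the
  origin. The group $C$ preserves both ends. So its action extends to a
  topological action on $\IR^n$ whose only fixed point is $0$.

  The homotopy equivalence $M_1 \to M_0$ lifts to a proper homotopy
  equivalence from $C \backslash \wt{M}_1$ to
  $(C \backslash S^{n-1}) \times \IR$. Hence the end of
  $C \backslash \wt{M}_1$ at the origin is tame, and its fundamental group
  maps isomorphically onto $\pi_1(C \backslash \wt{M}_1) = C$. Choose a
  neighborhood $Z$ of this end as in Siebenmann's theorem. Its preimage in
  $\IR^n - \{0\}$ is the universal covering $\wt{Z}$. Define
  $$U := \wt{Z} \cup \{0\}.$$
  This is an invariant compact PL submanifold of $\IR^n$, and both $U$ and
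  $\partial U = \partial \wt{Z}$ are simply connected.

  The homology of $(U,\wt{Z})$ is the trivial module $\IZ$ in degree $n$.
  So for $k < n$ the module $H_k(U,\partial U)$ vanishes unless $k = n-2$,
  and then it is finitely generated projective. By Poincar\'e duality the
  reduced cohomology of $U$ is a finitely generated projective
  $\IZ C$-module concentrated in degree two. The $\IZ$-dual $P$ of this
  module is again finitely generated projective, and $U$ is a compact Moore
  model for $P$. Since $\wt{Z}$ and $Z_1$ agree outside a compact subset of
  $\wt{M}_1$, equation~\eqref{eq:Z_1} yields
  $$[P] = \sigma(U) = \sigma(\wt{Z}) = \sigma(Z_1) = 2x.$$
  This is non-zero because $\Cl$ has order three, and
  (\ref{the:U:Moore}) is proved.

  The pair $(U,\partial U)$ is $(n-3)$-connected by the relative Hurewicz
  Theorem. Put $E = \IR^n - \inn(U)$. Alexander duality gives
  $\wt{H}_k(E) \cong H^{n-1-k}(U) = 0$ for $k \le n-4$, and $E$ is simply
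  connected by the Seifert--van Kampen Theorem. This
  proves~(\ref{the:U:connected}).
\end{proof}


\section{The passage from absolute retracts to manifolds}
\label{sec:manifolds}

The cells in Lemma~\ref{lem:aspherical} have small dimension and trivial
isotropy. We can therefore replace them by handles inside $\IR^n$.

\begin{lemma} \label{lem:V} Let $p = 23$, let $n \ge 8$ be even, and equip
  $\IR^n$ with the action of Theorem~\ref{the:U}. Then there is an invariant
  compact aspherical $n$-dimensional PL submanifold $V \subseteq \IR^n$ with
  $0 \in \inn(V)$ and $\sigma(V) \not= 0$.
\end{lemma}
\begin{proof}
  Apply Lemma~\ref{lem:aspherical} to the manifold $U$ of
  Theorem~\ref{the:U}. We obtain
  $U = K_0 \subseteq K_1 \subseteq \cdots \subseteq K_q = K$, where $K$ is
  aspherical, $\sigma(K) \not= 0$, and $K_{j+1}$ arises from $K_j$ by
  attaching one free $C$-cell of dimension at most three. We construct
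  inductively invariant compact $n$-dimensional PL submanifolds
  $V_j \supseteq U$ of $\IR^n$ and $C$-homotopy equivalences
  $h_j \colon K_j \to V_j$, such that $(V_j,\partial V_j)$ and
  $E_j := \IR^n - \inn(V_j)$ are $2$-connected. Then $V = V_q$ is the
  desired manifold. Start with $V_0 = U$.

  Let $\alpha \colon S^{k-1} \to K_j$ be the attaching map of one cell in
  the next orbit, where $0 \le k \le 3$. By the two connectivity
  assumptions, $h_j \circ \alpha$ is homotopic to a map into
  $\partial V_j = \partial E_j$, and the latter extends to a map
  $(D^k,S^{k-1}) \to (E_j,\partial E_j)$. The action on $E_j$ is free and
  PL, so $C \backslash E_j$ is a PL manifold. Since $2k < n$, the composite
  with the projection to $C \backslash E_j$ is homotopic, as a map of pairs,
  to a proper PL embedding. The embedded disc has codimension at least five.
  Hence a regular neighborhood of it is a $k$-handle
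  (see~\cite[Chapters~5--7]{Rourke-Sanderson}). Let $V_{j+1}$ be the union of
  $V_j$ and the $p$ disjoint lifts of this handle. The cores of the lifts
  are attached by a $C$-map $C \times S^{k-1} \to V_j$ which is
  $C$-homotopic to the one given by $h_j \circ \alpha$. This gives
  $h_{j+1}$.

  The space $E_{j+1}$ is homotopy equivalent to the complement of the cores
  in $E_j$. By general position it is $2$-connected. Let $H$ be the union of
  the new handles and a collar of $\partial V_j$ in $V_j$. The pair
  $(V_{j+1},H)$ is $2$-connected because $(V_j,\partial V_j)$ is. The pair
  $(H,\partial V_{j+1})$ is $2$-connected because the dual handles have
  index $n-k \ge 5$. So $(V_{j+1},\partial V_{j+1})$ is $2$-connected.
\end{proof}

We can now assemble the examples.

\begin{proof}[Proof of Theorem~\ref{the:main}]
  (\ref{the:main:AR}) Since $p \ge 23$, there is a finitely generated
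  projective $\IZ C$-module $P$ with $[P] \not= 0$. Lemmas~\ref{lem:Moore}
  and~\ref{lem:aspherical} produce a $3$-dimensional compact aspherical ANR
  $K$ with a $C$-action such that $\sigma(K) \not= 0$. The action has a
  fixed point, so its group of lifts is $\pi_1(K) \rtimes C$. Apply
  Lemma~\ref{lem:obstruction}.
  \\[2mm]
  (\ref{the:main:manifold}) Let $V$ be as in Lemma~\ref{lem:V}. The action
  on $\partial V$ is free and PL. Lift a triangulation of
  $C \backslash \partial V$ and subdivide barycentrically. This gives an
  invariant flag triangulation of $\partial V$, and $C$ permutes its vertex
  set $S$ freely. For $s \in S$ let $V_s \subseteq \partial V$ be the cell
  dual to $s$. Define
  $$M := \bigl((\IZ/2)^S \times V\bigr)/\!\sim,$$
  where $(w,y) \sim (w',y)$ if $w - w'$ is supported on
  $\{s \in S \mid y \in V_s\}$. This is the reflection group trick, applied
  with the commutator subgroup of the right-angled Coxeter group of the
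  triangulation. Since $V$ is aspherical and the triangulation is flag, $M$
  is a closed aspherical PL manifold of dimension $n$
  (see~\cite[Section~11.1]{Davis}).

  Let $C$ act on $(\IZ/2)^S$ by permuting the coordinates, and on $M$ by
  $c \cdot [w,y] = [cw,cy]$. The point $[w,y]$ is fixed if and only if
  $y = 0$ and $w$ is fixed. So there are $2^b$ fixed points, where
  $b = |S|/23$.

  The image $M'$ of $(\IZ/2)^S \times \partial V$ in $M$ is a compact
  polyhedron with a free PL action. Hence $\sigma(M') = 0$, and in the same
  way $\sigma(\partial V) = 0$. Excision gives an isomorphism of
  $\IZ C$-modules
  $$H_k(M,M') \cong \IZ\bigl[(\IZ/2)^S\bigr] \otimes_{\IZ} H_k(V,\partial V),$$
  with the diagonal action on the right. A free orbit in $(\IZ/2)^S$
  contributes a module induced from the trivial subgroup, whose class is
  zero. A fixed element contributes $H_k(V,\partial V)$. We conclude
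  \begin{equation} \label{eq:M}
    \sigma(M) = 2^b \cdot \sigma(V) \not= 0 \quad \text{in } \Cl \cong \IZ/3.
  \end{equation}
  By Lemma~\ref{lem:obstruction} the group $\Gamma$ is not of type $F_*$.
  \\[2mm]
  (\ref{the:main:Euclidean}) Take the manifold $M$ just constructed in
  dimension $n-2$, and a closed orientable surface $\Sigma$ of genus two
  with trivial action. The K\"unneth formula gives
  $$\sigma(M \times \Sigma) = \chi(\Sigma) \cdot \sigma(M) = -2 \cdot \sigma(M) \not= 0.$$
  So the group of lifts $\Gamma \times \pi_1(\Sigma)$ is not of type $F_*$.
  It acts properly and cocompactly on $\wt{M} \times \IR^2$. This
  contractible open PL manifold is simply connected at infinity and has
  dimension $n \ge 5$. By~\cite{Stallings} it is homeomorphic to $\IR^n$.
\end{proof}

It remains to derive the corollary.

\begin{proof}[Proof of Corollary~\ref{cor:models}]
  Put $\pi = \pi_1(M)$.
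  \\[1mm]
  (\ref{cor:models:normalizer}) A non-trivial finite subgroup
  $H \subseteq \Gamma$ meets $\pi$ trivially and so has order $23$. The set
  $\wt{M}^H$ lies over the finite set $M^C$ and is therefore discrete. By
  Smith theory it has the mod $23$ \v{C}ech cohomology of a point
  (see~\cite[Theorem~III.7.11]{Bredon}). Hence it is a single point. The
  normalizer of $H$ fixes this point. So it is finite, and thus equal to
  $H$.
  \\[1mm]
  (\ref{cor:models:MMQ}) Suppose that $X$ is a $\Gamma$-$CW$-model for
  $\eub{\Gamma}$ and an $n$-manifold. Then $\pi \backslash X$ is a connected
  $n$-manifold homotopy equivalent to $M$. Its $n$-th homology with
  $\IZ/2$-coefficients is non-zero, so it is closed. Hence $\Gamma$ is of
  type $F_*$, contrary to Theorem~\ref{the:main}~(\ref{the:main:manifold}).
  \\[1mm]
  (\ref{cor:models:linear}) Suppose that $\Gamma$ acts properly,
  cocompactly and locally linearly on a contractible manifold $X$ without
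  boundary. If the non-trivial finite subgroups of a virtually torsionfree
  group have finite normalizers, then each of its proper cocompact actions
  on a contractible manifold has discrete singular set
  (see~\cite[Proposition~2.3]{Connolly-Davis-Khan}).
  By~(\ref{cor:models:normalizer}) this applies to $\Gamma$. So $C$ acts on
  the closed manifold $\pi \backslash X$ with finitely many fixed points.

  Remove the interiors of small linear discs around these points, and call
  the result $X_0$. The action on $X_0$ is free. The compact manifold
  $C \backslash X_0$ is homotopy equivalent to a finite complex
  by~\cite{West}. Thus $X_0$ is $C$-homotopy equivalent to a finite free
  $C$-$CW$-complex, and $\sigma(X_0) = 0$. The action on
  $H_*(\pi \backslash X,X_0)$ is trivial, so $\sigma(\pi \backslash X) = 0$.
  On the other hand $H_*(\pi \backslash X) \cong H_*(\pi) \cong H_*(M)$ as
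  $\IZ C$-modules. This contradicts~\eqref{eq:M}.
\end{proof}


\end{document}
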